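\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\diag}{diag}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\theoremstyle{plain}
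\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Curves of genus one on modular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_{/\Q}$ be an elliptic curve without complex multiplication. We prove that every curve of genus one with Jacobian $E$, whose period is prime to an explicit integer $m_E$, embeds over $\Q$ in a quotient of some $J_0(N')$. The curve need not have local points, and the rank of $E$ is arbitrary. In contrast, there are abelian surfaces of $\GL_2$-type with torsors of arbitrarily large prime period which embed in no quotient of any $J_1(N')$.

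To treat curves without $p$-adic points, we realize Galois cohomology classes violating the Selmer condition at $p$ as limits of Kummer classes of Heegner points on Jacobians of increasing level at $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
By the modularity theorem, a curve of genus one over $\Q$ with a rational point is a quotient of a modular Jacobian. This article asks whether a curve of genus one \emph{without} rational points still lies on such a quotient. For curves with points everywhere locally, this is a conjecture of Jetchev--Stein \cite{JS} arising from Mazur's theory of visibility (\cite{Maz}, \cite{CM}). Conjecturally, only finitely many such curves have a given Jacobian. We consider the whole Weil--Ch\^atelet group, and answer the question away from finitely many primes depending only on the Jacobian.

The proof combines Sweeting's converse theorem \cite{Swe}, the lifting methods of Ramakrishna \cite{Ram02} and Khare--Larsen--Ramakrishna \cite{KLR}, and the $p$-adic variation of logarithms of Heegner points \cite{BDP}. The main new difficulty is caused by the primes at which the curve has no local points, especially those dividing its period.

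We state the results in Section \ref{intro:results}, describe what remains open in Section \ref{intro:conj}, and outline the argument in Section \ref{intro:overview}.

\subsection{Modular torsors}\label{intro:results}
An abelian variety over $\Q$ is \emph{modular} if it is isogenous to a product of abelian varieties $A_f$ attached to newforms of weight two and trivial character. Equivalently, it is a quotient of some $J_0(N')$.

\begin{definition}
A torsor $X$ under an abelian variety $A_{/\Q}$ is \emph{modular} if there is an injective homomorphism $A\hookrightarrow C$ to a modular abelian variety such that $[X]$ maps to zero in $\HH^1(\Q,C)$.
\end{definition}

In this case $X$ is the fiber of $C\to C/A$ over a rational point. Conversely, a closed immersion of $X$ in an abelian variety $C$ induces an injective homomorphism $A\hookrightarrow C$ killing $[X]$.

Let $E_{/\Q}$ be an elliptic curve of conductor $N$, with Tamagawa numbers $c_\ell$ and Hecke eigenvalues $a_\ell$.

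\begin{assumption}\label{noCM}
The curve $E$ does not have complex multiplication.
\end{assumption}

By Serre's theorem \cite{Ser72}, the representation $G_\Q\to\mathrm{Aut}(E[p])$ is surjective for all but finitely many primes $p$. Let $s_E$ be the product of the exceptions, and set
\[
m_E:=6\cdot N\cdot s_E\cdot\prod_{\ell\,\Vert\, N}c_\ell\,(\ell-a_\ell).
\]

\begin{thmx}\label{thmA}
Under Assumption \ref{noCM}, every torsor under $E$ of period prime to $m_E$ is modular.
\end{thmx}

For instance, if $E$ is the curve $y^2+y=x^3-x$, the theorem applies to all torsors of period prime to $2\cdot3\cdot19\cdot37$.

\subsubsection{Relation to the visibility of Shafarevich--Tate groups.}
Jetchev--Stein proved that classes of order $2$ and $3$ in $\Sh(E/\Q)$ are modular \cite[Section 7]{JS}, using the abelian surfaces constructed by Klenke \cite{Kle} and Mazur \cite{Maz}. The closest earlier result is due to Tamiozzo \cite{Tam}. Under suitable hypotheses on a semistable curve $E$ and a prime $p$, he proved that the classes in $\Sh(E/\Q)[p]$ are modular, by showing that the classes of Bertolini--Darmon \cite{BD} are visible. Theorem \ref{thmA} requires no local solubility, allows arbitrary prime powers in the period, and does not assume semistability.

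\subsubsection{Relation to abelian points.}
A torsor under $E$ with a point over a number field $F$ embeds in $\mathrm{Res}_{F/\Q}E$ (see \cite{AS}). When $F/\Q$ is abelian, this restriction of scalars is a quotient of some $J_1(N')$. This cannot give Theorem \ref{thmA}, because there are local obstructions to the existence of abelian points on curves of genus one \cite{Cla}. In higher dimension, we find local obstructions to the embedding itself.

\begin{thmx}\label{thmB}
Suppose Assumption \ref{noCM} holds. Let $F$ be the cubic subfield of $\Q(\mu_9)$, and let $A$ be the kernel of the trace $\mathrm{Res}_{F/\Q}E\to E$. For every prime $p\equiv1\pmod 3$ not dividing $s_E$, there is a torsor of period $p$ under $A$ which embeds in no quotient of any $J_1(N')$.
\end{thmx}

The abelian surface $A$ is itself a quotient of some $J_1(N')$: it is attached to a cubic twist of the newform of $E$.

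\subsection{A conjecture}\label{intro:conj}
We expect the restrictions in Theorem \ref{thmA} to be unnecessary.

\begin{conjecture}
Every curve of genus one over $\Q$ embeds in a modular abelian variety.
\end{conjecture}

We do not prove this in full. Our arguments say nothing about the primes dividing $m_E$, or about Jacobians with complex multiplication.

\subsection{Overview of the proof}\label{intro:overview}
Fix $p\nmid m_E$ and an embedding $\overline{\Q}\hookrightarrow\overline{\Q}_p$. We show that $\HH^1(\Q,E[p^n])$ is generated by classes coming from $\HH^1(\Q,T_g)$, where $T_g$ is the Galois lattice of a varying newform $g$ congruent to $E$ modulo a power of $p$. The local behavior of $g$ is dictated by the ramification of the class, and we arrange the following.

\begin{assumption}\label{assum:g}
The newform $g$ has weight two, trivial character, level $N_g$ prime to $p\ge5$, and Fourier coefficients in $\Z_p$. Writing $V_g=T_g\otimes\Q_p$, we require that
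\begin{itemize}
\item[(1)] $G_\Q\to\mathrm{Aut}(T_g)$ is surjective, and some prime $q_0$ divides $N_g$ exactly once;
\item[(2)] $\dim\HH^1(G_S,V_g)=1$ for a finite set of primes $S$ containing the divisors of $pN_g$.
\end{itemize}
\end{assumption}

Here $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. When $L(g,1)\neq0$, the line $\HH^1(G_S,V_g)$ violates the Selmer condition at $p$, so it does not come from points of $A_g$. It is nevertheless accounted for by points on other modular abelian varieties.

\begin{thmx}\label{thmC}
Under Assumption \ref{assum:g}, for every $n\ge1$ the image of $\HH^1(G_S,T_g)\to\HH^1(\Q,T_g/p^n)$ consists of modular classes, in the sense of Definition \ref{def:modular}.
\end{thmx}

To prove Theorem \ref{thmC}, we regard $g$ as a point of the Hecke algebra $\T$ of level $N_gp^\infty$. Newforms with a prescribed root number at $p$ are Zariski dense in $\mathrm{Spec}\,\T$, and a single element of $\T$ interpolates the logarithms of their Heegner points. It follows that $g$ lies in the closure of a set of newforms of positive rank over $\Q$. A cohomology class with coefficients in $\T$ then carries their Kummer classes to $g$.

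\begin{remark}
Limits of Kummer classes in towers of increasing level at $p$ appear in Howard's big Heegner points \cite{How} and in Fornea's plectic Heegner classes \cite{For}; the latter need not be Selmer. Both constructions use nearly ordinary families. We work with all newforms of level $N_gp^\infty$, so $g$ may be supersingular.
\end{remark}

\section{Preliminaries}
For a prime $v$, we write $I_v\subset G_v$ for inertia and decomposition groups and $\Fr_v$ for an arithmetic Frobenius. We denote by $c_v$ the restriction to $G_v$ of a cohomology class $c$, and set $h^i=\dim\HH^i$. The $p$-adic cyclotomic character is $\epsilon$. For a finite $G_S$-module $M$ of odd order, $\Sh^i_S(M)$ is the kernel of $\HH^i(G_S,M)\to\bigoplus_{v\in S}\HH^i(G_v,M)$.

\subsection{Modular classes}
\begin{definition}\label{def:modular}
Let $M$ be a finite $G_\Q$-module. A class $c\in\HH^1(\Q,M)$ is \emph{modular} if there is an equivariant injection $M\hookrightarrow C(\overline{\Q})$, with $C$ a modular abelian variety, such that $c$ maps to zero in $\HH^1(\Q,C)$.
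\end{definition}

For example, if $B$ is modular, the Kummer class in $\HH^1(\Q,B[n])$ of a rational point is modular.

\begin{lemma}\label{formal}
Let $M,M'$ be finite $G_\Q$-submodules of modular abelian varieties, and let $\varphi\colon M\to M'$ be equivariant.
\begin{itemize}
\item[(1)] Modular classes form a subgroup of $\HH^1(\Q,M)$, and modular torsors form a subgroup of $\HH^1(\Q,E)$.
\item[(2)] If $c$ is modular, so is $\varphi_*c$. The converse holds if $\varphi$ is injective.
\item[(3)] The image in $\HH^1(\Q,E)$ of a modular class of $\HH^1(\Q,E[n])$ is a modular torsor.
\end{itemize}
\end{lemma}
\begin{proof}
If two classes die in $C_1$ and $C_2$ respectively, both die in the quotient of $C_1\times C_2$ by the antidiagonal copy of $M$ (resp.\ of $E$). This gives (1).

Suppose that $c$ dies in $C\supset M$, and that $M'\subset A'$ with $A'$ modular. Then $A'$ injects in $(C\times A')/\{(x,-\varphi(x)):x\in M\}$, where $\varphi_*c$ dies. This proves (3) and the first claim in (2). The second claim is immediate from the definition.
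\end{proof}

\subsection{Auxiliary primes}
Fix $p\ge5$ and a surjective representation $\rb\colon G_\Q\to\GL_2(\F_p)$ with cyclotomic determinant. Let $\ad$ be its adjoint representation on matrices of trace zero, and put $\ad^*=\Hom(\ad,\mu_p)$. We identify $\rb$ with $\rb^{\,*}=\Hom(\rb,\mu_p)$.

All \emph{lifts} of $\rb$, or of $\rb\vert_{G_v}$, are required to have determinant $\epsilon$. A lift $\rho_j\colon G_\Q\to\GL_2(\Z/p^j)$ is surjective by \cite[IV, \S3.4, Lemma 3]{Ser68}. We write $F_j$ for the field it cuts out.

\begin{definition}
A prime $q$ is \emph{$\rho_j$-auxiliary of sign $\pm$} if $\rho_j$ is unramified at $q$ and $\rho_j(\Fr_q)=\pm\diag(2,1)$ for a suitable choice of $G_q$.
\end{definition}

Such a prime satisfies $q\equiv2\pmod{p^j}$, and in particular $q\not\equiv\pm1\pmod p$. For $M=\ad$ or $\ad^*$, the space $\HH^1(G_q,M)$ is a plane containing the line of unramified classes $M/(\Fr_q-1)M$. The same holds for $M=\rb$ if the sign is $+$. If the sign is $-$, then
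\begin{equation}\label{negative}
\HH^1(G_q,\rb)=0.
\end{equation}

\begin{lemma}\label{cheb}
For $M\in\{\rb,\ad,\ad^*\}$, let $H_M\subset\HH^1(\Q,M)$ be a finite-dimensional subspace. Then the evaluation map $G_{F_j}\to\bigoplus_M\Hom(H_M,M)$ is surjective. Consequently, there are infinitely many $\rho_j$-auxiliary primes $q$ of either sign at which all these classes are unramified and the localizations $H_M\to M/(\Fr_q-1)M$ are any prescribed linear maps.
\end{lemma}
\begin{proof}
We first check that $\HH^1(\GL_2(\Z/p^j),M)=0$. For $M=\rb$ or $\ad^*$, a central element acts by a scalar different from $1$. For $M=\ad$ and $j=1$, the group injects in the torus invariants of the $\HH^1$ of the upper unipotent subgroup. This $\HH^1$ is a line on which $\diag(a,d)$ acts by $(a/d)^{-2}$, so the invariants vanish. For $j\ge2$, the equivariant homomorphisms from $\ker(\GL_2(\Z/p^j)\to\GL_2(\F_p))$ to $\ad$ form a line. Its transgression is non-zero, since every matrix modulo $p^2$ reducing to $\mat1101$ has $p$-th power $\mat1p01$.

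Hence restriction to $G_{F_j}$ is injective on each $H_M$. The three modules are absolutely irreducible and pairwise non-isomorphic. If the evaluation map were not onto, some non-zero element of some $H_M$ would therefore vanish on $G_{F_j}$. For the last claim, choose $\sigma$ with $\rho_j(\sigma)=\pm\diag(2,1)$. A cocycle $h$ satisfies $h(\tau\sigma)=h(\tau)+h(\sigma)$ for $\tau\in G_{F_j}$, and we conclude by Chebotarev's theorem.
\end{proof}

\subsection{Selmer structures}
Let $M=\rb$ or $\ad$. A Selmer structure $\cL$ is a collection of subspaces $\cL_v\subset\HH^1(G_v,M)$, equal to the unramified subspace for almost all primes $v$. It defines $\Sel_\cL\subset\HH^1(\Q,M)$, and the annihilators $\cL_v^\perp$ define $\Sel^*_\cL\subset\HH^1(\Q,M^*)$. Since $\rb$ is odd, the Greenberg--Wiles formula \cite[Section 2.3]{DDT} reads
\begin{equation}\label{GW}
\dim\Sel_\cL-\dim\Sel^*_\cL=-1+\sum_{v\neq\infty}\big(\dim\cL_v-h^0(G_v,M)\big).
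\end{equation}
The next lemma is standard; compare \cite{Ram02}, \cite{MR}, \cite{Zha}.

\begin{lemma}\label{lower}
Let $q$ be an auxiliary prime, of sign $+$ if $M=\rb$, such that $\cL_q$ is the unramified line. Suppose there are $h\in\Sel_\cL$ and $\phi\in\Sel^*_\cL$ with $h_q\neq0$ and $\phi_q\neq0$. If $\cL_q$ is replaced by any other line, then $\Sel_\cL$ and $\Sel^*_\cL$ are replaced by their subspaces of classes vanishing at $q$.
\end{lemma}
\begin{proof}
If $h'$ lies in the new Selmer group, global reciprocity gives $\langle h'_q,\phi_q\rangle=0$. Thus $h'_q$ is unramified, and so it is zero. The argument for the dual group is the same, with $h$ in place of $\phi$.
\end{proof}

\section{Heegner points of increasing level}\label{sec:heegner}
In this section we prove Theorem \ref{thmC}. We suppose that Assumption \ref{assum:g} holds.

\subsection{A non-zero logarithm}
By \cite{BFH} and \cite{FH}, there is an imaginary quadratic field $K$, with character $\chi_K$, in which all primes dividing $2pN_g$ split and such that $L(g\otimes\chi_K,s)$ vanishes to order at most one at $s=1$. Choose a prime of $K$ above each divisor of $pN_g$; above $p$ take the one given by the embedding in $\overline{\Q}_p$. Every integer $N'$ dividing a power of $pN_g$ then determines an ideal $\mathfrak{N}'$ of norm $N'$, and a Heegner point
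\[
y_{N'}:=\sum_{[\mathfrak{a}]\in\mathrm{Pic}(\mathcal{O}_K)}\Big(\big(\mathbb{C}/\mathfrak{a},\ \mathfrak{N}'^{-1}\mathfrak{a}/\mathfrak{a}\big)-\infty\Big)\ \in\ J_0(N')(K).
\]
These points are compatible under pushforward by all degeneracy maps, which fix $\infty$ and permute the ideal classes.

For a newform $f$ of such a level $N_f$, let $y_f\in A_f(K)$ be the image of $y_{N_f}$, and let $w(f)$ be the global root number. Modulo torsion, complex conjugation acts on $y_{N_f}$ as the Fricke involution \cite{GZ}. Therefore
\begin{equation}\label{conj}
\overline{y}_f=-w(f)\cdot y_f\qquad\text{in }A_f(K)\otimes\Q.
\end{equation}
For any cusp form $f$ of weight two, $\log_f$ denotes the $p$-adic abelian logarithm attached to the differential $\omega_f=f(q)\,dq/q$.

We use the following two results.

\begin{theorem}[{\cite[Corollaries B and C]{Swe}}]\label{sweeting}
Let $g$ be a non-CM newform of weight two, trivial character and level prime to $p\ge5$. Suppose that some prime divides $N_g$ exactly once, that the Galois image on $T_g$ contains $\mathrm{SL}_2(\Z_p)$, and that all primes dividing $pN_g$ split in $K$. Then the Bloch--Kato Selmer group of $V_g$ over $K$ has odd dimension. If this dimension is one, then $L'(g/K,1)\neq0$.
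\end{theorem}

\begin{theorem}[{$p$-adic analytic subgroup theorem, \cite[Theorem 2.2]{FP}}]\label{subgroup}
Let $A$ be an abelian variety over $\overline{\Q}$, let $\mathfrak{v}\subset\mathrm{Lie}\,A$ be a $\overline{\Q}$-subspace, and let $y\in A(\overline{\Q})$ satisfy $0\neq\log(y)\in\mathfrak{v}\otimes\mathbb{C}_p$. Then $y$ lies in an algebraic subgroup whose Lie algebra is contained in $\mathfrak{v}$.
\end{theorem}

\begin{lemma}\label{nonzero}
We have $\log_g(y_g)\neq0$.
\end{lemma}
\begin{proof}
The Bloch--Kato Selmer group of $V_g$ over $K$ is the sum of those of $V_g$ and $V_g\otimes\chi_K$ over $\Q$. The first has dimension at most one by Assumption \ref{assum:g}(2). So does the second, by Gross--Zagier and Kolyvagin--Logachev (\cite{GZ}, \cite{KL}). Theorem \ref{sweeting} gives $L'(g/K,1)\neq0$, so $y_g$ has infinite order by \cite{GZ}.

By \eqref{conj}, the identity component of the Zariski closure of $\Z y_g$ is defined over $\Q$. As $A_g$ is $\Q$-simple, $\Z y_g$ is Zariski dense. The claim follows from Theorem \ref{subgroup} applied to $\mathfrak{v}=\ker\omega_g$.
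\end{proof}

\subsection{The Hecke algebra}
Let $D$ be the quaternion algebra over $\Q$ ramified at $\{q_0,\infty\}$, and let $R\subset D$ be an Eichler order of level $N_g/q_0$. Put $\Gamma=\PGL_2(\Z_p)$, with principal congruence subgroups $\Gamma_r$. The profinite set
\[
\mathcal{X}:=D^\times\backslash\widehat{D}^\times/\widehat{\Q}^\times\textstyle\prod_{\ell\neq p}R_\ell^\times
\]
is a finite disjoint union of $\Gamma$-orbits with finite stabilizers. Let $\mathcal{C}$ be the direct summand of $C(\mathcal{X},\Z_p)$ on which the Atkin--Lehner involutions at the primes dividing $N_g$ act as they do on the Jacquet--Langlands transfer of $g$.

The operators $T_\ell$, for $\ell\nmid pN_g$, generate a reduced finite flat $\Z_p$-algebra of endomorphisms of $\mathcal{C}^{\Gamma_r}$. Let $\T_r$ be its local factor determined by $g$, and set
\[
\T:=\varprojlim_r\T_r.
\]
The idempotents defining the $\T_r$ cut out a $\Gamma$-equivariant direct summand $\mathcal{C}'$ of $\mathcal{C}$, on which $\T$ acts faithfully. By \cite{Car}, there is a $G_S$-representation $\mathbf{T}$, free of rank two over $\T$, on which $\Fr_\ell$ has trace $T_\ell$. In particular $\T$ is a quotient of a universal deformation ring, so it is complete local Noetherian.

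The $\overline{\Q}_p$-points of the rings $\T_r$ are newforms $f$ of weight two, trivial character and level dividing $N_gp^\infty$. We call them the \emph{classical points} of $\T$. We write $\p_f\subset\T$ for the associated prime ideal, and $V_f=(\mathbf{T}/\p_f)\otimes\Q_p$. This is a direct summand of $V_p(A_f)$, cut out by a prime of the Hecke field.

\subsection{Density of newforms with prescribed root number}
Fix $s\in\{\pm1\}$. Let $\mathcal{F}_s$ be the set of classical points whose local root number at $p$ is $s$.

\begin{proposition}\label{density}
An element of $\T$ vanishing at every point of $\mathcal{F}_s$ is zero.
\end{proposition}

The proof follows the method of ``capture'' of Colmez--Dospinescu--Pa\v{s}k\=unas \cite{CDP}, keeping track of the sign.

\begin{proof}
Let $\psi$ be a character of $\Z_p^\times$ of conductor $p^r$, with $r\ge2$ and $\psi(-1)=s$. Let $\sigma_\psi$ be the representation of $\Gamma$ induced from the character $\mat abcd\mapsto\psi(a/d)$ of the subgroup defined by $c\equiv0\pmod{p^r}$. Since $\psi^2$ also has conductor $p^r$, the representation $\sigma_\psi$ is irreducible of dimension $p^{r-1}(p+1)$, and it determines $\psi$ up to inversion.

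If a generic irreducible representation of $\PGL_2(\Q_p)$ contains $\sigma_\psi$, it has a twist whose conductor equals that of its central character. It is therefore a principal series $\pi(\mu,\mu^{-1})$ with $\mu\vert_{\Z_p^\times}=\psi$ (see \cite{Cas}), and its root number is $\mu(-1)=s$.

Let $I\subset\Z_p[[\Gamma]]$ be the two-sided ideal of measures annihilating all these $\sigma_\psi$, and let $\overline{I}$ be its image in $\Omega=\F_p[[\Gamma]]$. We claim that $I=0$. Summing $(\dim\sigma_\psi)^2$ over the representations of level $r$ gives
\begin{equation}\label{growth}
\dim_{\F_p}(\Omega/\overline{I})_{\Gamma_r}\ \ge\ \tfrac14\,p^{r-2}(p-1)^2\cdot p^{2r-2}(p+1)^2\ \gg\ p^{3r}.
\end{equation}
Suppose that $I\neq0$. As $\Z_p[[\Gamma]]/I$ has no $p$-torsion, $\overline{I}\neq0$. The group $\Gamma$ has no non-trivial finite normal subgroup, so the Noetherian ring $\Omega$ is prime \cite[Theorem A]{AB}. By Goldie's theorem, $\overline{I}$ contains a non-zero-divisor. Hence $\Omega/\overline{I}$ is a finitely generated torsion module over the Noetherian domain $\Omega_1=\F_p[[\Gamma_1]]$. It is thus a quotient of a finite sum of modules $\Omega_1/\Omega_1b$ with $b\neq0$.

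The graded ring of $\Omega_1$ is $\F_p[x,y,z]$. Setting $P=p^{r-1}$, we obtain
\[
\dim(\Omega_1/\Omega_1b)_{\Gamma_r}\le\dim\F_p[x,y,z]/(\mathrm{gr}\,b,x^P,y^P,z^P)=O(p^{2r}).
\]
This contradicts \eqref{growth}, and the claim follows.

By the Hahn--Banach theorem, the $\Q_p$-valued linear combinations of matrix coefficients of the $\sigma_\psi$ are dense in $C(\Gamma,\Q_p)$. The space $\mathcal{C}'[1/p]$ is a continuous $\Gamma$-equivariant quotient of a finite sum of copies of $C(\Gamma,\Q_p)$. So the smooth vectors of $\mathcal{C}'[1/p]$ involving only the types $\sigma_\psi$ are dense. On these vectors $\T$ acts semisimply through points of $\mathcal{F}_s$. An element vanishing on $\mathcal{F}_s$ therefore kills $\mathcal{C}'$.
\end{proof}

\subsection{Interpolation of logarithms}
For a classical point $f$, write $L(f,s)=\prod_\ell P_{f,\ell}(\ell^{-s})^{-1}$. The numbers $P_{f,\ell}(\ell^{-1})$ are non-zero.

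\begin{proposition}\label{interp}
There is an element $\mathscr{L}\in\T$ such that, for every classical point $f$,
\[
\mathscr{L}(f)=\log_f(y_f)\cdot\prod_{\ell\mid pN_g}P_{f,\ell}(\ell^{-1}).
\]
\end{proposition}

For a single form this is the comparison underlying the formulas of \cite{BDP} and \cite{LZZ}. The argument with $U_p$ given below, valid for every level at $p$, also appears in \cite[Section 4.5]{BT}.

\begin{proof}
Let $\mathcal{V}$ be the ring of functions on the ordinary locus of the $p$-adic completion of $X_0(N_g^2)_{/\Z_p}$. By the $q$-expansion principle \cite{Kat}, the map $\mathcal{V}\to\Z_p[[q]]$ is injective with torsion-free cokernel.

The form $f^\flat=\sum_{(k,pN_g)=1}a_k(f)q^k$ has level $N'=N_g^2p^a$ for some $a\ge1$. The canonical subgroup embeds the ordinary locus in $X_0(N')$, so $f^\flat$ is a $p$-adic modular form of weight two and tame level $N_g^2$. Let $\theta=q\,d/dq$. As $i\to\infty$, the forms $\theta^{(p-1)p^i-1}(f^\flat)/E_{p-1}^{2p^i}$ of weight zero converge to
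\[
\Phi_f:=\sum_{(k,pN_g)=1}\frac{a_k(f)}{k}\,q^k\ \in\ \mathcal{V}\otimes_{\Z_p}\T/\p_f.
\]
Consider the series $\sum_{(k,pN_g)=1}k^{-1}T_k\,q^k\in\T_r[[q]]$. Since $\T_r$ is reduced, it belongs to $\mathcal{V}\otimes\T_r[1/p]$, and hence to $\mathcal{V}\otimes\T_r$.

The CM points occurring in $y_{N_g^2}$ are ordinary, and they form a divisor defined over $K\subset\Q_p$. Summing the series over them gives compatible elements of the rings $\T_r$, that is, an element $\mathscr{L}\in\T$. By our choice of the prime above $p$, the canonical subgroup sends these points to the CM points occurring in $y_{N'}$.

We claim that $\Phi_f(x)=\log_{f^\flat}(x-\infty)$ for every $\overline{\Q}_p$-point $x$ in a non-cuspidal ordinary residue disc. On an open disc, an abelian integral is given by a convergent power series \cite[Section 3]{KRZB}. Both sides have differential $\omega_{f^\flat}$, so their difference $\Delta$ is constant on each residue disc.

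The divisor $U_p(x)$ consists of the quotients of $x$ by its $p$ non-canonical subgroups of order $p$. These points lie in a single ordinary residue disc, and every non-cuspidal ordinary disc arises in this way. The sum of $\Phi_f$ over $U_p(x)$ vanishes, because the $q$-expansion of $\Phi_f$ is supported on exponents prime to $p$. The sum of the logarithms vanishes too, because $U_pf^\flat=0$ and $U_p(\infty)=p\cdot\infty$. Hence $p\Delta=0$, which proves the claim.

We deduce that $\mathscr{L}(f)=\log_{f^\flat}(y_{N'})$. Now $f^\flat=\prod_{\ell\mid pN_g}P_{f,\ell}([\ell])f$, where $([d]f)(z)=f(dz)$. Moreover $\omega_{[d]f}$ is $d^{-1}$ times the pullback of $\omega_f$ by a degeneracy map. The formula follows from the compatibility of the points $y_{N'}$.
\end{proof}

\subsection{Upshot}
\begin{proof}[Proof of Theorem \ref{thmC}]
The residual representation has no invariants and $p$ is odd. So $\mathrm{R}\Gamma(G_S,\mathbf{T})$ is represented by a complex $P^1\to P^2$ of finite free $\T$-modules, compatibly with base change. At a classical point, the Euler characteristic formula gives $h^1(G_S,V_f)=1+h^2(G_S,V_f)$. Thus $P^1\to P^2$ is surjective after localization at $\p_g$. Consequently there is a class
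\[
\mathbf{z}\in\HH^1(G_S,\mathbf{T})
\]
with non-zero specialization at $g$. The module $\HH^1(G_S,T_g)$ is free of rank one, and we write this specialization as $p^e\kappa$ with $\kappa$ a generator.

\smallskip
\emph{Newforms of positive rank.} Consider the following conditions on a classical point $f$:
\begin{itemize}
\item[(a)] $\mathscr{L}(f)\neq0$;
\item[(b)] $\HH^2(G_S,V_f)=0$;
\item[(c)] $\dim V_f^{I_\ell}\le\dim V_g^{I_\ell}$ for all $\ell\mid N_g$.
\end{itemize}
Dimensions are taken over the coefficient field. The conditions are Zariski open, and they hold at $g$ by Lemma \ref{nonzero} and Proposition \ref{interp}. Choose $t\in\T$ with $t(g)\neq0$ such that they hold whenever $t(f)\neq0$. Take $s=-w(g)$ and put
\[
\mathcal{F}:=\{f\in\mathcal{F}_s\ :\ t(f)\neq0\}.
\]

Let $f\in\mathcal{F}$ and $\ell\mid N_g$. The Swan conductor at $\ell$ depends only on the residual representation. So (c) implies $\mathrm{ord}_\ell N_f\ge\mathrm{ord}_\ell N_g$, and equality holds since $N_f$ divides $N_gp^\infty$. The Atkin--Lehner condition in the definition of $\mathcal{C}$ now shows that $f$ and $g$ have the same root number at $\ell$. As $g$ has root number $+1$ at $p$, we get $w(f)=s\cdot w(g)=-1$.

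By (a) and \eqref{conj}, $A_f(\Q)\otimes\Q$ is a non-zero vector space over the Hecke field. Its Kummer image therefore has non-zero projection to $\HH^1(G_S,V_f)$, which is a line by (b). In other words,
\begin{equation}\label{kummer}
\HH^1(G_S,V_f)\ \subset\ A_f(\Q)\otimes\Q_p\qquad\forall\ f\in\mathcal{F}.
\end{equation}

\smallskip
\emph{Passage to finite level.} Let $J=\bigcap_{f\in\mathcal{F}}\p_f$. The ideal $tJ$ vanishes on $\mathcal{F}_s$, so it is zero by Proposition \ref{density}. Hence $J\subset\p_g$. Put $m=n+e$. Since $\T$ is compact and $\p_g+p^m\T$ is open, there are $f_1,\dots,f_k\in\mathcal{F}$, with distinct prime ideals, such that
\[
J_0:=\p_{f_1}\cap\dots\cap\p_{f_k}\ \subset\ \p_g+p^m\T.
\]
The module $\mathbf{T}/J_0$ is a lattice in $\bigoplus_iV_{f_i}$. It is thus a direct summand of $T_p(B)$ for some abelian variety $B$ isogenous to $\prod_iA_{f_i}$.

Let $z_B\in\HH^1(\Q,T_p(B))$ be the image of $\mathbf{z}$. By \eqref{kummer}, a non-zero multiple of $z_B$ lies in $B(\Q)\otimes\Z_p$. The cokernel of the Kummer map embeds in the Tate module of $\HH^1(\Q,B)$, which is torsion-free. So $z_B$ itself lies in $B(\Q)\otimes\Z_p$, and its image in $\HH^1(\Q,B[p^m])$ is modular.

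Pushing forward along $B[p^m]\to T_g/p^m$, we find that $p^e\kappa\in\HH^1(\Q,T_g/p^m)$ is modular. This class is the image of $\kappa\bmod p^n$ under the injection $p^e\colon T_g/p^n\to T_g/p^m$. Lemma \ref{formal} concludes the proof.
\end{proof}

\section{Lifts with prescribed local behavior}\label{sec:lifts}
In this section and the next, Assumption \ref{noCM} holds, $p\nmid m_E$, and $\rb=E[p]$. We fix $n\ge1$ and write $\rho_n$ for the representation on $E[p^n]$. A lift of $\rb\vert_{G_p}$ is \emph{flat} if its finite quotients come from finite flat group schemes over $\Z_p$.

\begin{definition}
A lift $\rho_v\colon G_v\to\GL_2(\Z_p)$ of $\rho_n\vert_{G_v}$ is \emph{admissible} if
\begin{itemize}
\item[$\bullet$] for $v\neq p$, it is isomorphic to the Tate module of an elliptic curve over $\Q_v$;
\item[$\bullet$] for $v=p$, it is flat and has no non-zero invariants.
\end{itemize}
\end{definition}

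The Tate module of $E$ is admissible at every prime.

\begin{theorem}\label{lifting}
Let $S$ be a finite set of primes containing the divisors of $Np$. Let $\rho_v$ be an admissible lift for each $v\in S$, and let $m\ge n$. There is a newform $g$ of weight two, trivial character and level prime to $p$, whose Galois representation is a lift $\rho\colon G_\Q\to\GL_2(\Z_p)$ of $\rho_n$, such that:
\begin{itemize}
\item[(1)] for $v\in S$, the restriction $\rho\vert_{G_v}$ is congruent modulo $p^m$ to a conjugate of $\rho_v$ by a matrix in $1+p\mathrm{M}_2(\Z_p)$;
\item[(2)] outside $S$, the lift $\rho$ ramifies only at $\rb$-auxiliary primes of sign $-$, and at least one of these divides $N_g$ exactly once.
\end{itemize}
\end{theorem}

Closely related statements are proved in \cite{CP}, \cite{KR}, \cite{FKP} and \cite{NP}. We include a proof because we need all new primes to have sign $-$: by \eqref{negative}, they then have no effect on the Selmer groups of $\rb$.

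\subsection{Local conditions}
We use three kinds of sets $X_v$ of lifts of $\rb\vert_{G_v}$ to $\Z_p$.
\begin{itemize}
\item[(i)] For $v=p$, let $X_p$ consist of the flat lifts. Flat lifts form a formally smooth functor whose tangent space $Z_p\subset Z^1(G_p,\ad)$ has dimension four (\cite{Ram93}, \cite[Section 2.4.1]{CHT}).
\item[(ii)] For $q\notin S$ auxiliary of sign $-$, let $X_q$ consist of the \emph{special} lifts. These are the lifts conjugate to $\eta\otimes\mat\epsilon*01$, where $\eta$ is the unramified quadratic character. Such a lift is given by its stable line and by two arbitrary values of $*$, on Frobenius and on a generator of tame inertia. So this functor is formally smooth, with a tangent space $Z_q$ of dimension three. The image of $Z_q$ in $\HH^1(G_q,\ad)$ is the ramified line $\HH^1(G_q,\F_p\mathbf{e})$, where $\mathbf{e}=\mat0100$.
\item[(iii)] For $v\in S\setminus\{p\}$, let $X_v$ consist of all lifts congruent to $\rho_v$ modulo $p^m$.
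\end{itemize}
Write $X_{v,j}$ for the reduction of $X_v$ modulo $p^j$. A cocycle $z\in Z^1(G_v,\ad)$ acts on lifts modulo $p^{j+1}$ through multiplication by $1+p^jz$. In cases (i) and (ii), $Z_v$ contains the coboundaries and the fibers of $X_{v,j+1}\to X_{v,j}$ are $Z_v$-orbits. The analogue in case (iii) is a special case of \cite[Section 4]{FKP}.

\begin{lemma}\label{smooth}
In case (iii), if $m$ is large enough, there is a three-dimensional subspace $Z_v\subset Z^1(G_v,\ad)$, containing the coboundaries, such that the fibers of $X_{v,j+1}\to X_{v,j}$ are $Z_v$-orbits for all $j\ge m$.
\end{lemma}
\begin{proof}
Write the universal lifting ring $R_v$ as a quotient of a power series ring over $\Z_p$ in $d=\dim Z^1(G_v,\ad)$ variables. Lifts to $\Z_p$ become points of $(p\Z_p)^d$, and the action of $z\in\F_p^d$ becomes translation by $p^jz$. Let $x$ be the point $\rho_v$, and let $V$ be the associated $\Q_p$-representation.

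We have $\Hom_{G_v}(V,V(1))=0$. For potentially good reduction this follows from weights. For potentially multiplicative reduction, $V$ is a quadratic twist of a non-split extension of $\Q_p$ by $\Q_p(1)$, and the claim is clear. Hence $\HH^2(G_v,\ad\,V)=0$ and $\dim Z^1(G_v,\ad\,V)=3$. The completion of $R_v[1/p]$ at $x$ represents the lifts of $V$ \cite[Section 2.3]{Kis}, so it is a power series ring in three variables. Near $x$, the set of lifts is therefore an analytic submanifold of dimension three.

Let $\Lambda$ be the intersection of its tangent space with $\Z_p^d$, and let $\Lambda'$ be a complement. For $m$ large, the implicit function theorem gives
\[
X_v=\{x+\lambda+\varphi(\lambda)\ :\ \lambda\in p^m\Lambda\},
\]
where $\varphi(0)=0$, and $\varphi(\lambda)-\varphi(\lambda')\in p^{j+1}\Lambda'$ whenever $\lambda-\lambda'\in p^j\Lambda$. We take $Z_v=\Lambda/p\Lambda$. It contains the coboundaries, because infinitesimal conjugation by an element of $\mathrm{M}_2(\Z_p)$ gives an integral tangent vector.
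\end{proof}

\subsection{Correcting a lift at finitely many primes}
The following lemma and its proof adapt the doubling argument of Khare--Larsen--Ramakrishna \cite{KLR}.

\begin{lemma}\label{doubling}
Let $\rho_j$ be a lift of $\rb$ modulo $p^j$, unramified outside a finite set $S'\ni p$. Suppose that $\Sh^1_{S'}(\ad)=\Sh^1_{S'}(\ad^*)=0$, and let $z_v\in\HH^1(G_v,\ad)$ for $v\in S'$. Then there are a set $Q$ of at most two $\rho_j$-auxiliary primes of sign $-$ outside $S'$, and a class $h\in\HH^1(G_{S'\cup Q},\ad)$, such that
\[
h_v=z_v\quad\forall\ v\in S',\qquad h_q\in\HH^1(G_q,\F_p\mathbf{e})\quad\forall\ q\in Q.
\]
\end{lemma}
\begin{proof}
Identify $\mu_p$ with $\F_p$ by means of a generator $\zeta$. Let $q$ be auxiliary of sign $-$, and let $\tau_q\in I_q$ multiply $q^{1/p}$ by $\zeta$. For $h\in\HH^1(G_q,\ad)$, write $h(\tau_q)=r_q(h)\,\mathbf{e}$, and let $t_q(h)$ be the upper left entry of $h(\Fr_q)$. Then $(r_q,t_q)$ are coordinates on $\HH^1(G_q,\ad)$, and the required condition at $q$ is $t_q(h)=0$. With a suitable choice of sign, independent of $q$, Tate's pairing with an unramified class $\phi\in\HH^1(G_q,\ad^*)$ is
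\begin{equation}\label{pairing}
\langle h,\phi\rangle=r_q(h)\cdot\phi(\Fr_q)(\mathbf{e}).
\end{equation}

Put $Y=\HH^1(G_{S'},\ad^*)$, and let $F'/F_j$ be the extension cut out by $Y$. By Lemma \ref{cheb}, there is $\gamma\in G_\Q$ with $\rho_j(\gamma)=-\diag(2,1)$ and
\[
\phi(\gamma)(\mathbf{e})=-\sum_{v\in S'}\langle z_v,\phi_v\rangle\qquad\forall\ \phi\in Y.
\]
Let $\mathcal{Q}$ be the set of primes $q\notin S'$ having a Frobenius element in $\gamma G_{F'}$, and fix such an element for each of them. This set has positive density. For $q\in\mathcal{Q}$, Poitou--Tate duality provides two classes unramified outside $S'\cup\{q\}$:
\begin{itemize}
\item[$\bullet$] a class $h^q\in\HH^1(\Q,\ad)$ with $h^q_v=z_v$ for $v\in S'$ and $r_q(h^q)=1$, by the choice of $\gamma$;
\item[$\bullet$] a class $\phi^q\in\HH^1(\Q,\ad^*)$ ramified at $q$, because $\Sh^1_{S'}(\ad)=0$.
\end{itemize}
The number $t_q(h^q)$ has a constant value $\beta$ on a subset $\mathcal{Q}'\subset\mathcal{Q}$ of upper density $\delta>0$. It suffices to find distinct $q,q'\in\mathcal{Q}'$ such that
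\begin{equation}\label{pair}
t_{q'}(h^q)=t_q(h^{q'})=-\beta,
\end{equation}
for then $h=\frac12(h^q+h^{q'})$ has the required properties.

Global reciprocity for $h^{q'}$ and $\phi^q$, together with \eqref{pairing}, gives
\[
\sum_{v\in S'}\langle z_v,\phi^q_v\rangle+b_q\cdot t_q(h^{q'})+\phi^q(\Fr_{q'})(\mathbf{e})=0,
\]
where $b_q\neq0$ depends only on $\phi^q$. So, for fixed $q$, condition \eqref{pair} prescribes the upper left entry of $h^q(\Fr_{q'})$ and the value $\phi^q(\Fr_{q'})(\mathbf{e})$.

Take distinct $q_1,\dots,q_k\in\mathcal{Q}'$. By looking at ramification, the classes $h^{q_i}$ are linearly independent, and the $\phi^{q_i}$ are linearly independent modulo $Y$. By Lemma \ref{cheb}, they define a surjection $G_{F'}\to\ad^k\oplus(\ad^*)^k$. Hence the elements of $\gamma G_{F'}$ which, for every $i$, violate one of the two prescriptions attached to $q_i$ have relative measure $(1-p^{-2})^k$. This set is stable under conjugation by $G_{F'}$, so the union of its $G_\Q$-conjugates has measure at most $(1-p^{-2})^k$. For $k$ large this is less than $\delta$. By Chebotarev's theorem, some $q'\in\mathcal{Q}'\setminus\{q_1,\dots,q_k\}$ satisfies \eqref{pair} with some $q=q_i$.
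\end{proof}

\subsection{Proof of Theorem \ref{lifting}}
We enlarge $m$ so that Lemma \ref{smooth} applies at every $v\in S\setminus\{p\}$. Throughout, $S'$ denotes the union of $S$ with a finite set of auxiliary primes of sign $-$, which grows during the proof. We start with one $\rho_n$-auxiliary prime.

\smallskip
\emph{Lifting to precision $m$.} Let $n\le j<m$. Suppose that $\rho_j$ lifts $\rho_n$, is unramified outside $S'$, and restricts at each $v\in S'$ to $\rho_v\bmod p^j$. Here $\rho_v$ is a special lift for $v\in S'\setminus S$. This holds for $j=n$.

By Lemma \ref{cheb}, we may add $\rho_j$-auxiliary primes of sign $-$ to $S'$ until $\Sh^1_{S'}(\ad)$ and $\Sh^1_{S'}(\ad^*)$ vanish. At each new prime $q$, the restriction of $\rho_j$ is $\eta\otimes\diag(\epsilon,1)$, and we choose a special lift $\rho_q$ of it.

By duality $\Sh^2_{S'}(\ad)=0$. As there are no local obstructions, $\rho_j$ has a lift $\rho'$ modulo $p^{j+1}$ unramified outside $S'$. Define $z_v$ by $\rho_v\equiv(1+p^jz_v)\rho'\vert_{G_v}$. Apply Lemma \ref{doubling} to $\rho'$, and set $\rho_{j+1}=(1+p^jh)\rho'$. At $v\in S'$, it agrees with a conjugate of $\rho_v$ by a matrix in $1+p^j\mathrm{M}_2(\Z_p)$, and we replace $\rho_v$ by this conjugate. At $q\in Q$ it is special, hence the reduction of a special lift to $\Z_p$. We add $Q$ to $S'$ and continue until we reach $\rho_m$.

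\smallskip
\emph{Lifting to characteristic zero.} We follow Ramakrishna \cite{Ram02}. For $v\in S'$, let $\mathcal{N}_v$ be the image of $Z_v$ in $\HH^1(G_v,\ad)$, and take the unramified condition elsewhere. We have $\dim\mathcal{N}_v=h^0(G_v,\ad)$ for $v\neq p$, and $\dim\mathcal{N}_p=h^0(G_p,\ad)+1$. So $\dim\Sel_\mathcal{N}=\dim\Sel^*_\mathcal{N}$ by \eqref{GW}. By Lemmas \ref{cheb} and \ref{lower}, we may add $\rho_m$-auxiliary primes of sign $-$ until both groups vanish. Poitou--Tate duality then gives
\[
\Sh^2_{S'}(\ad)=0,\qquad\HH^1(G_{S'},\ad)\twoheadrightarrow\bigoplus_{v\in S'}\HH^1(G_v,\ad)/\mathcal{N}_v.
\]
Suppose that $j\ge m$ and $\rho_j\vert_{G_v}\in X_{v,j}$ for all $v\in S'$. By the first property, $\rho_j$ lifts modulo $p^{j+1}$. By the second, the lift can be modified by a global cocycle so that its restrictions lie in the sets $X_{v,j+1}$. In the limit we obtain $\rho\colon G_{S'}\to\GL_2(\Z_p)$ with $\rho\vert_{G_v}\in X_v$ for all $v\in S'$.

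\smallskip
\emph{Modularity.} The lift $\rho$ is finitely ramified, flat at $p$, and has determinant $\epsilon$. Its reduction is modular, and absolutely irreducible over $\Q(\mu_p)$. By the theorem of Wiles and Taylor--Wiles in the form given by Diamond \cite{Dia}, $\rho$ is attached to a newform $g$ of weight two and trivial character, whose level is prime to $p$ by flatness. For $q\in S'\setminus S$, the special lift $\rho\vert_{G_q}$ is ramified, since otherwise $a_q(g)=-(q+1)$ would violate the Weil bound. Hence $q$ divides $N_g$ exactly once. \qed

\section{Proof of Theorem \ref{thmA}}
Multiplication by $p^{n-1}$ induces a reduction map $\HH^1(\Q,E[p^n])\to\HH^1(\Q,\rb)$. Let $\mathcal{H}_n$ be its image, and let $\mathcal{M}_n\subset\mathcal{H}_n$ be the image of the subgroup of modular classes. The main task is to show that $\mathcal{M}_n=\mathcal{H}_n$.

\subsection{Selmer structures attached to local lifts}
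Let $T$ be a lift of $\rb\vert_{G_v}$ to $\Z_p$ with $T^{G_v}=0$, and put $W=T\otimes\Q_p/\Z_p$. Define
\[
\cL(T):=\mathrm{Im}\big(\HH^1(G_v,T)\to\HH^1(G_v,\rb)\big).
\]
By local duality,
\begin{equation}\label{perp}
\cL(T)^\perp=\ker\big(\HH^1(G_v,\rb)\to\HH^1(G_v,W)\big)=\delta_T\big(W^{G_v}/pW^{G_v}\big),
\end{equation}
where $\delta_T$ is the connecting map. The group $W^{G_v}$ is finite. Hence $\cL(T')=\cL(T)$ for every lift $T'$ congruent to $T$ modulo a large enough power of $p$.

The space \eqref{perp} has dimension $h^0(G_v,\rb)$. It lies in $\cL(T)$, because the connecting map on $W^{G_v}$ factors through $\HH^1(G_v,T)$. The local Euler characteristic formula then gives
\[
\cL(T)=\cL(T)^\perp\quad\text{if }v\neq p,\qquad\dim\cL(T)=h^0(G_p,\rb)+2\quad\text{if }v=p.
\]

For $\ell\nmid Np$ we use two examples. The space $\cL(T_pE)$ is the unramified subspace. If $T$ is the Tate module of a Tate curve, then $\cL(T)$ is its Kummer image, namely the image of $\HH^1(G_\ell,\mu_p)$. In this case the classes of $\cL(T)$ map $I_\ell$ to the line $\mu_p\subset\rb$, and the unramified ones form a hyperplane in $\cL(T)$.

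\begin{definition}
A Selmer structure $\cL$ on $\rb$ is \emph{admissible} if $\cL_v=\cL(T_v)$ for admissible lifts $T_v$, almost all equal to $T_pE$.
\end{definition}

For such a structure, \eqref{GW} gives
\begin{equation}\label{core}
\Sel^*_\cL=\{c\in\Sel_\cL\ :\ c_p\in\cL_p^\perp\},\qquad\dim\Sel_\cL=\dim\Sel^*_\cL+1.
\end{equation}
Let $q$ be a $\rho_n$-auxiliary prime of sign $+$. The Tate curve with parameter $q^{p^n}$ gives an admissible lift at $q$, whose local condition is a ramified line. By \emph{switching at $q$} we mean replacing $T_pE$ by this lift.

\begin{proposition}\label{selmer}
If $\cL$ is admissible, then $\Sel_\cL\subset\mathcal{M}_n$.
\end{proposition}
\begin{proof}
By \eqref{core}, it suffices to treat a class $c\in\Sel_\cL\setminus\Sel^*_\cL$. Any non-zero $\phi\in\Sel^*_\cL$ is linearly independent of $c$. Lemma \ref{cheb} provides a $\rho_n$-auxiliary prime $q$ of sign $+$ with $c_q=0$ and $\phi_q\neq0$. By Lemma \ref{lower}, applied with $h=\phi$, switching at $q$ keeps $c$ in $\Sel_\cL\setminus\Sel^*_\cL$ and lowers $\dim\Sel^*_\cL$. We may thus assume that $\Sel_\cL=\F_pc$.

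Apply Theorem \ref{lifting} to the lifts $T_v$, with $m$ large and $S$ containing all primes where $T_v\neq T_pE$. We obtain a newform $g$ such that $T_g/p^n=E[p^n]$ and $\cL(T_g\vert_{G_v})=\cL_v$ for $v\in S$. Let $S'$ be the union of $S$ with the set of primes dividing $N_g$. By \eqref{negative}, reduction gives an injection
\[
\HH^1(G_{S'},T_g)/p\ \hookrightarrow\ \Sel_\cL=\F_pc.
\]
The module $\HH^1(G_{S'},T_g)$ has positive rank by the Euler characteristic formula. So it is free of rank one, with a generator $\kappa$ reducing to $c$. In particular $g$ satisfies Assumption \ref{assum:g}. By Theorem \ref{thmC}, the image of $\kappa$ in $\HH^1(\Q,E[p^n])$ is modular.
\end{proof}

\subsection{Local analysis of a class}
\begin{lemma}\label{local}
Let $c\in\mathcal{H}_n$.
\begin{itemize}
\item[(1)] If $\ell\mid N$, then $\HH^1(G_\ell,\rb)=0$.
\item[(2)] If $\ell\nmid Np$ and $c$ is ramified at $\ell$, there is an admissible lift at $\ell$, given by a Tate curve, whose line $\mu_p\subset\rb$ equals $c(I_\ell)$.
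\item[(3)] There is an admissible lift $T$ at $p$ with $c_p\in\cL(T)$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Since $p\nmid m_E$, the usual filtration of $E(\Q_\ell)$ shows that $E(\Q_\ell)[p]=0$. The claim follows from $h^1(G_\ell,\rb)=2h^0(G_\ell,\rb)$.

(2) Let $\tilde{c}\in\HH^1(\Q,E[p^n])$ reduce to $c$. Its restriction to $I_\ell$ is a $G_\ell$-equivariant homomorphism $\Z_p(1)\to E[p^n]$ with non-zero reduction. Its image is a copy of $\mu_{p^n}$, with quotient $\Z/p^n$ by the Weil pairing. The class of this extension lies in $\Q_\ell^\times/(\Q_\ell^\times)^{p^n}$. Any representative of positive valuation is the parameter of a Tate curve with the required properties.

(3) If $E(\Q_p)[p]=0$, then $\cL(T_pE)=\HH^1(G_p,\rb)$ by \eqref{perp}. Suppose that $E(\Q_p)$ contains a point $u$ of order $p$. The group $E(\Q_p)[p^\infty]$ injects in $E(\F_p)$, which has order less than $p^2$. So it is generated by $u$, the reduction is ordinary, and $\rb\vert_{G_p}=\mu_p\oplus\F_pu$.

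If $n\ge2$, take $T=T_pE$. The class $\delta_T(u)$ dies under the map $\HH^1(G_p,E[p])\to\HH^1(G_p,E[p^n])$, which is adjoint to reduction. Hence $c_p$ is orthogonal to $\delta_T(u)$, and $c_p\in\cL(T)$ by \eqref{perp}.

If $n=1$, consider the pairs $(b,a)\in\HH^1(G_p,\mu_p)\oplus\HH^1(G_p,\F_p)$ in which $b$ is the Kummer class of a unit and $a$ is unramified. They form a plane in $\HH^1(G_p,\rb)$, so some non-zero pair is orthogonal to $c_p$. The lift
\[
\big(1+p\mat{-a}{b}{0}{a}\big)\cdot\diag(\epsilon,1)\pmod{p^2}
\]
is flat. Indeed, this is clear when $a=0$ or $b=0$, and the flat lifts modulo $p^2$ form an affine space. By formal smoothness it is the reduction of a flat lift $T$ to $\Z_p$. We have $\delta_T(u)=(b,a)\neq0$, so $W^{G_p}=\F_pu$. Thus $T$ is admissible, and $c_p\in\cL(T)$ by \eqref{perp}.
\end{proof}

\subsection{Upshot}
A class in $\mathcal{H}_n$ need not belong to any single admissible Selmer group. We show that it is a sum of classes which do.

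\begin{proposition}\label{decompose}
We have $\mathcal{M}_n=\mathcal{H}_n$.
\end{proposition}
\begin{proof}
Let $c\in\mathcal{H}_n$. By Lemma \ref{local}(1),(3), there are an admissible structure $\cL$ and a finite set $\Sigma$ of primes not dividing $Np$ such that
\[
c_v\in\cL_v\qquad\forall\ v\notin\Sigma.
\]
We argue by induction on $\lvert\Sigma\rvert$. The case $\Sigma=\emptyset$ is Proposition \ref{selmer}.

By that proposition, we may add any element of $\Sel_\cL$ to $c$. Using \eqref{core}, we arrange that
\begin{equation}\label{generic}
c_p\notin\cL_p^\perp.
\end{equation}
Pick $\ell\in\Sigma$. If $c$ is unramified at $\ell$, we take $T_\ell=T_pE$ and remove $\ell$ from $\Sigma$. Otherwise, we take for $T_\ell$ the lift of Lemma \ref{local}(2). Let $\cL'$ be obtained from $\cL$ by replacing $\cL_\ell$ with its hyperplane of unramified classes. By \eqref{GW}, $\dim\Sel_{\cL'}=\dim\Sel^*_{\cL'}$.

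Suppose that this dimension is positive, and choose non-zero $h\in\Sel_{\cL'}$ and $\phi\in\Sel^*_{\cL'}$. The class $h$ is not a multiple of $c$, because it is unramified at $\ell$. The class $\phi$ is not a multiple of $c$, by \eqref{generic}. So there is a linear form on the span of $c,h,\phi$ which kills $c$ but neither $h$ nor $\phi$. Lemma \ref{cheb} gives a $\rho_n$-auxiliary prime $q\notin\Sigma$ of sign $+$, with $T_q=T_pE$, such that
\[
c_q=0,\qquad h_q\neq0,\qquad\phi_q\neq0.
\]
Switch both $\cL$ and $\cL'$ at $q$. The conditions $c_v\in\cL_v$ for $v\notin\Sigma$ are preserved, and $\dim\Sel_{\cL'}$ drops by Lemma \ref{lower}.

After finitely many steps $\Sel_{\cL'}=0$. By \eqref{core} there is a non-zero class $c'\in\Sel_\cL$, and it must be ramified at $\ell$. Both $c$ and $c'$ map $I_\ell$ onto the same line, through its cyclic tame quotient. So $c-\lambda c'$ is unramified at $\ell$ for some $\lambda\in\F_p$. This class lies in $\mathcal{H}_n$, and it satisfies the conditions $\cL_v$ outside $\Sigma$. Taking $T_\ell=T_pE$, the induction hypothesis gives $c-\lambda c'\in\mathcal{M}_n$. Finally $c'\in\mathcal{M}_n$ by Proposition \ref{selmer}.
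\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $p\nmid m_E$. We show by induction on $n$ that every class in $\HH^1(\Q,E[p^n])$ is modular, the case $n=0$ being trivial. By Proposition \ref{decompose}, such a class is the sum of a modular class and a class with zero reduction. The latter comes from $\HH^1(\Q,E[p^{n-1}])$, so it is modular by Lemma \ref{formal}(2).

The map $\HH^1(\Q,E[p^n])\to\HH^1(\Q,E)[p^n]$ is surjective. By Lemma \ref{formal}(3), every torsor of $p$-power period is modular. A torsor of period prime to $m_E$ is a sum of such torsors, and Lemma \ref{formal}(1) completes the proof.
\end{proof}

\section{A local obstruction in dimension two}
\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\rb=E[p]$, and let $\chi\colon\mathrm{Gal}(F/\Q)\to\F_p^\times$ be a cubic character. The absolutely irreducible module $M=\rb\otimes\chi$ is a direct summand of $A[p]$. The maximal abelian subfield of $\Q(E[p])$ is $\Q(\mu_p)$, so $\Q(E[p])$ is linearly disjoint from $F$. Hence there is a prime $\ell\nmid3Np$ with
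\[
\chi(\Fr_\ell)=\xi\neq1,\qquad\rb(\Fr_\ell)=\diag(-\xi^{-1},\xi).
\]
Then $\ell\equiv-1\pmod p$, and $\Fr_\ell$ has eigenvalues $-1$ and $\xi^2$ on $M$. This has two consequences.

First, $\ell$ is an eigenvalue of $\Fr_\ell$ on $M$, so $\HH^1(G_\ell,M)$ contains a ramified class. A class in $\HH^1(\Q,\Hom(M,\mu_p))$ vanishing at almost all primes is inflated from $\mathrm{Gal}(F(E[p])/\Q)$, by Chebotarev's theorem. It is zero, because a central element of this group acts by $-1$. By Poitou--Tate duality, $\HH^1(\Q,M)\to\HH^1(G_\ell,M)$ is surjective. We fix a class $c\in\HH^1(\Q,M)$ ramified at $\ell$.

Second, $\ell$ is not an eigenvalue of $\Fr_\ell$ on $\mathrm{End}(M)$. It follows that every two-dimensional $p$-adic representation with reduction $M$, whatever its determinant, is unramified at $\ell$. Indeed, reduce modulo the smallest power of the uniformizer for which inertia acts non-trivially. This would give a non-zero Frobenius-equivariant map $\Z_p(1)\to\mathrm{End}(M)\otimes\overline{\F}_p$.

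Now let $A\hookrightarrow C$ be an injective homomorphism to a quotient of $J_1(N')$. The representation $V_p(C)\otimes\overline{\Q}_p$ is a sum of two-dimensional representations. Those with reduction $M$ have no residual constituent in common with the others. So there is a $G_\Q$-stable decomposition $C[p^\infty]=W'\oplus W''$, where $M\subset W'$ and $W'$ is unramified at $\ell$.

The restriction of $c$ to $I_\ell$ is a non-zero homomorphism to $W'$. Therefore $c$ has non-zero image in $\HH^1(G_\ell,C[p^\infty])$. This group injects in $\HH^1(\Q_\ell,C)$, since $C(\Q_\ell)\otimes\Q_p/\Z_p=0$. Thus the torsor under $A$ defined by $c$ does not become trivial in $C$. Taking $C=A$ shows that its period is $p$.
\end{proof}

\end{document}
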